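\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\title{A tame--wild dichotomy for triangulated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 16G60, 18G80; Secondary 16E45, 16G50, 03C60}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Cor}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lemma]{Definition}
\newtheorem{Rem}[Lemma]{Remark}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
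\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fmod}{mod}

\begin{document}

\begin{abstract}
We prove that a Hom-finite algebraic triangulated category with split idempotents over an algebraically closed field is either tame or wild, and not both. This applies, for instance, to stable categories of Cohen--Macaulay modules over Gorenstein isolated singularities of any dimension. The proof uses endofinite objects in place of matrix reductions. In the wild case it gives an embedding of the problem of pairs of matrices which preserves and reflects degenerations and has a definable left inverse. For module categories this proves Prest's conjecture that wild algebras have an undecidable theory of modules.
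\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be a finite dimensional algebra over an algebraically closed field $k$. The $A$-modules of a given dimension form a variety with an action of a general linear group, and two kinds of information are read off from this action. The closures of the orbits give the degeneration order, which Riedtmann and Zwara \cite{Riedtmann,Zwara} described by short exact sequences. The number of parameters needed to list the orbits gives the representation type. Here the basic result is Drozd's dichotomy \cite{Drozd,CB88}: either the indecomposable modules of each dimension lie on finitely many curves, or their classification contains that of pairs of matrices up to simultaneous similarity.

The theory of degenerations has been carried over to triangulated categories. Jensen, Su and Zimmermann \cite{JSZ} treated derived categories, and Yoshino \cite{Yoshino} treated stable categories of Cohen--Macaulay modules; see \cite{Marquardt} for recent work. Saor\'\i n and Zimmermann \cite{SZ} considered the compact objects of an arbitrary compactly generated algebraic triangulated category. They showed that a distinguished triangle
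$$Z\stackrel{\binom vu}{\lra}Z\oplus M\lra N\lra Z[1]$$
with $v$ nilpotent exists precisely when there is a one-parameter family, in an axiomatic sense, with generic member $M$ and special member $N$. In this case one writes $M\leq_\Delta N$. Thus families make sense in such a category even when no variety of objects is available, and one may ask whether the dichotomy holds there as well.

So far this has been established case by case. Bekkert and Drozd \cite{BD} proved it for derived categories of finite dimensional algebras; see also \cite{GK,Bautista}. Drozd and Greuel \cite{DG} proved it for Cohen--Macaulay modules in dimension one. These proofs translate the category into a matrix problem and apply the reduction algorithm for bocses. For singularities of higher dimension the results known to us concern particular classes, such as minimally elliptic singularities \cite{DGK} or graded modules over homogeneous coordinate rings \cite{FP}.

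Our main result, Theorem~\ref{main}, proves the dichotomy for every Hom-finite algebraic triangulated $k$-category with split idempotents. Either the indecomposable objects in each bounded set lie on finitely many curves, or there are three parallel morphisms $f_0,f_1,f_2$ such that the cones of
$$1\otimes f_0+a\otimes f_1+b\otimes f_2$$
reproduce the classification of pairs of square matrices $(a,b)$. The characteristic is arbitrary, no generator or t-structure is needed, and the category may be periodic. A relative version, proved at the same time, includes module categories. Unlike Drozd's theorem for algebras, ours does not assert that the curves are rational, and in our generality they need not be.

The method is to take the generic member of a family and to forget that it is linear over a function field. It then becomes an endofinite object. Either these objects carry a nilpotent endomorphism of a special kind, which lets us encode the five subspace problem, or every indecomposable generic member depends on at most one parameter. Generic modules were introduced into the study of tameness by Crawley-Boevey \cite{CB91,CB92}, who derived their structure from the reduction algorithm. We use them to replace that algorithm.

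In the wild case the method also gives a left inverse of the embedding, built from finitely many representable functors. We deduce that the embedding reflects degenerations. We also deduce that the theory of modules over any wild finite dimensional $k$-algebra interprets the theory of pairs of linear operators. This is the direction ``wild implies undecidable'' of Prest's conjecture \cite[Chapter 17]{Prest}, which Gregory and Prest \cite{GP} proved for finitely controlled wild algebras.

The paper is organised as follows. Section~\ref{defsection} defines families and the two representation types. Section~\ref{toolsection} collects what we need about endofinite objects and shows how they give rise to families. Section~\ref{mainsection} proves Theorem~\ref{main}. Section~\ref{lastsection} gives the applications to singularities, degenerations and module categories.

\section{Defining representation type}\label{defsection}

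\subsection{Families of objects}

Throughout, $k$ is an algebraically closed field and $\cT$ is an essentially small algebraic triangulated $k$-category with split idempotents and finite dimensional morphism spaces. We fix a small dg category $\cA$ such that $\cT$ is the category of compact objects of $\cD=\cD(\cA)$; see \cite{Keller}. Unadorned $\Hom$ and $\End$ are taken in $\cD$, and unadorned tensor products over $k$.

For a $k$-algebra $R$, not necessarily commutative, let $\cD_R$ be the derived category of dg $R$-$\cA$-bimodules. Its compact objects form the thick subcategory $\cT_R$ generated by the objects $R\otimes X$ with $X\in\cT$.

\begin{Def}
A \emph{family} over $R$ is an object $\cE$ of $\cT_R$. For a right $R$-module $U$ we write $U\otimes_R\cE$ for the derived tensor product. It lies in $\cT$ when $U$ is finite dimensional. If $R$ is commutative and finitely generated, the \emph{fibres} of $\cE$ are the objects $(R/\fm)\otimes_R\cE$ for the maximal ideals $\fm$.
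\end{Def}

We often regard a family as an object of $\cD$, equipped with a homomorphism $R\to\End(\cE)$. For a class $\mathcal C$ of objects, $\mathcal C^{*\ell}$ denotes the class of iterated extensions of $\ell$ objects of $\mathcal C$. We write $\Add X$ for the class of direct summands of coproducts of copies of $X$.

\begin{Def}
A set of objects of $\cT$ is \emph{bounded} if, for some $X\in\cT$ and some $\ell$, all its members are direct summands of objects of $\{X\}^{*\ell}$. An object of $\cD$ is \emph{built from} $X\in\cT$ if it is a direct summand of an object of $(\Add X)^{*\ell}$ for some $\ell$. It has \emph{finite level} if it is built from some $X\in\cT$.
\end{Def}

Every family $\cE$ is a direct summand of an object of $\{R\otimes X\}^{*\ell}$ for some $X$ and $\ell$. So its fibres form a bounded set, and all the objects $U\otimes_R\cE$ are built from one object $X$.

\subsection{Tame and wild categories}

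We fix a set $\cS$ of objects of $\cT$ such that, for each $X\in\cT$, we have $\Hom(S,X)=0$ for all but finitely many $S\in\cS$. An object $Y\in\cD$ is \emph{admissible} if $\Hom(S,Y)=0$ for all $S\in\cS$. For objects built from a given $X$ this amounts to finitely many conditions. Let $\cX$ be the category of admissible objects of $\cT$.

The main case is $\cS=\emptyset$, where $\cX=\cT$. If $A$ is a finite dimensional algebra, $\cT=D^b(\fmod A)$ and $\cS=\{A[i]:i\neq0\}$, then $\cX=\fmod A$.

We call a family $\cE$ over $R$ \emph{faithful} if the functor $U\mapsto U\otimes_R\cE$, on finite dimensional modules, takes values in $\cX$, preserves indecomposability and sends non-isomorphic modules to non-isomorphic objects.

\begin{Def}\label{tamedef}
The category $\cX$ is \emph{tame} if the following holds for every bounded set of pairwise non-isomorphic indecomposable objects of $\cX$. There are an integer $n$ and finitely many faithful families $\cG_i$, over coordinate rings $R_i$ of smooth affine curves, such that all but finitely many members of the set have the form
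$$(R_i/\fm^j)\otimes_{R_i}\cG_i,\qquad\fm\text{ a maximal ideal of }R_i,\quad 1\leq j\leq n.$$
\end{Def}

Let $\Lambda=k\langle a,b\rangle$ be the free algebra on two generators.

\begin{Def}\label{wilddef}
The category $\cX$ is \emph{wild} if there are morphisms $f_0,f_1,f_2:X_0\to X_1$ in $\cT$ such that the family
$$\cone\big(1\otimes f_0+a\otimes f_1+b\otimes f_2:\Lambda\otimes X_0\lra\Lambda\otimes X_1\big)$$
over $\Lambda$ is faithful. We denote the associated functor on $\Lambda$-modules by $F$.
\end{Def}

Note that $F(U)$ is the cone of the morphism $U\otimes X_0\to U\otimes X_1$ given by the same formula. Hence Definition~\ref{wilddef} involves only the triangulated structure of $\cT$.

\section{Some tools on endofinite objects}\label{toolsection}

We begin with the ghost lemma. It is well known (see \cite{Rouquier}) and follows by induction on $\ell$. We use it in $\cD$ and in $\cD_R$.

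\begin{Lemma}\label{ghost}
Let $Z$ be a direct summand of an object of $(\Add X)^{*\ell}$. A composite of $\ell$ morphisms, each inducing zero on $\Hom(X,-)$, induces zero on $\Hom(Z,-)$. In particular, $\Hom(X,Z)=0$ implies $Z=0$.
\end{Lemma}

\subsection{Definable subquotients}

For a morphism $f:X\to X'$ in $\cT$ and $Y\in\cD$, let $f^*(Y)\subseteq\Hom(X,Y)$ be the image of $\Hom(X',Y)$. If $X''\stackrel g\to X\stackrel f\to X'\to X''[1]$ is distinguished, then $f^*(Y)=\{v:vg=0\}$. The two descriptions show that subfunctors of the form $f^*$ are closed under finite sums, finite intersections, and projections $\Hom(X_1\oplus X_2,-)\to\Hom(X_1,-)$.

\begin{Def}
A \emph{definable datum} consists of finitely many formal quotients $\Xi=f^*/g^*$ of such subfunctors and finitely many formal maps between them. A formal map is specified by a subfunctor $h^*$ of some $\Hom(X_1\oplus X_2,-)$. The datum is \emph{valid} on $Y$ if $g^*(Y)\subseteq f^*(Y)$ for each quotient, and each $h^*(Y)$ is the preimage of the graph of a linear map between the spaces $\Xi(Y)$ concerned.
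\end{Def}

A morphism between two objects on which the datum is valid induces maps on all the $\Xi$, and these commute with the maps of the datum. A datum which is valid on $Y$ is valid on $\Add Y$, and there each $\Xi$ commutes with coproducts. We always include among the $\Xi$ the functors $\Hom(X,-)$, $f^*$ and $\Hom(X,-)/f^*$ for all $X$ and $f$ occurring in the datum.

An object $Y\in\cD$ is \emph{endofinite} if $\Hom(X,Y)$ has finite length over $\End(Y)$ for every $X\in\cT$. Direct summands of endofinite objects are endofinite. If $D$ is a division algebra over $k$, then every object of $\cT_D$ is endofinite and has finite level.

We use two facts from \cite[Section 1]{Krause} and \cite{KR}. First, an endofinite object $Y$ is pure injective: the restriction of $\Hom(-,Y)$ to $\cT$ is an injective $\cT$-module, all of whose endomorphisms come from $\End(Y)$. Second, $Y$ is a coproduct of indecomposable objects with local endomorphism rings. The quotient of such a local ring by its radical is called the \emph{residue algebra} of the indecomposable object.

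An $\End(Y)$-module will be called \emph{definable} if it is isomorphic to a subquotient of $\Hom(X,Y)$ for some $X\in\cT$. The next lemma is a triangulated form of familiar facts on endofinite modules \cite{CB92}.

\begin{Lemma}\label{endofinite}
Let $Y$ be endofinite of finite level, let $\Gamma=\End(Y)$, and let $J$ be the Jacobson radical of $\Gamma$.
\begin{enumerate}
\item Every finite collection of definable $\Gamma$-modules and $\Gamma$-linear maps between them is the value at $Y$ of a definable datum valid on $Y$.
\item The ideal $J$ is nilpotent.
\item The object $Y$ is a coproduct of copies of finitely many pairwise non-isomorphic indecomposable objects $G_i$. The simple definable $\Gamma$-modules are the modules
$$\Theta_i=\Hom(G_i,Y)/J\Hom(G_i,Y).$$
If $D_i$ is the residue algebra of $G_i$, then $\End_\Gamma(\Theta_i)=D_i^{op}$. Regarding $\Theta_i$ as a functor by {\rm(1)}, we have $\Theta_i(G_i)=D_i$ and $\Theta_i(G_j)=0$ for $j\neq i$.
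\item A morphism in $\Add Y$ which is bijective on every $\Theta_i$ is an isomorphism.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) It is enough to show that every submodule of $\Hom(X,Y)$ has the form $f^*(Y)$. By taking sums we may suppose that the submodule is cyclic, generated by $v$. Let $f^*(Y)$ be the smallest submodule of this form containing $v$, and let $w\in f^*(Y)$. Then $vg=0$ implies $wg=0$ for every morphism $g$ of $\cT$ with target $X$. So $v\mapsto w$ defines a map from the $\cT$-module generated by $v$ to $\Hom(-,Y)$. By pure injectivity $w\in\Gamma v$.

(2) Let $Y$ be built from $X$. A power of $J$ annihilates the finite length module $\Hom(X,Y)$, and Lemma~\ref{ghost} applies.

(3) Let $\varepsilon\in\Gamma$ be the idempotent of a summand $G$ with local endomorphism ring. Then $\Hom(G,Y)=\Gamma\varepsilon$ has simple top, and the endomorphism ring of this top is $(\varepsilon\Gamma\varepsilon/\varepsilon J\varepsilon)^{op}$. The top is the unique simple module not annihilated by $\varepsilon$, and it determines $G$ up to isomorphism. Since $\varepsilon\Hom(X,Y)=\Hom(X,G)\neq0$, it is a composition factor of $\Hom(X,Y)$. Thus it is definable, and only finitely many $G$ occur. Conversely, a simple definable module extends by (1) to a functor commuting with coproducts, so it is not annihilated by all the $\varepsilon$.

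(4) For $X'\in\cT$, apply (1) to a composition series of $\Hom(X',Y)$ and to isomorphisms of its factors with the $\Theta_i$. It follows that the morphism is bijective on $\Hom(X',-)$. The objects $X'$ generate $\cD$.
\end{proof}

\subsection{From endofinite objects to families}

Let $\bF$ be the free field on $a$ and $b$. It is the universal localisation of $\Lambda$ at all full matrices, and it is a division algebra with centre $k$ \cite{Amitsur,Cohn}. Universal localisations of $\Lambda$ are hereditary \cite{BergmanDicks}. Every full matrix becomes invertible when $a$ and $b$ are replaced by suitable square matrices over $k$; see \cite{Amitsur,DM}.

We consider two situations in which a division algebra $D$ is a filtered colimit of algebras $R$, which we call its \emph{models}.
\begin{itemize}
\item[(a)] $D$ is a field, and $R$ runs through its regular finitely generated subalgebras.
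\item[(b)] $D=\bF$, and $R$ runs through the universal localisations of $\Lambda$ at finitely many full matrices.
\end{itemize}

\begin{Lemma}\label{spread}
Let $Y\in\cT_D$, and consider a definable datum valid on $Y$. There are a model $R$ and a family $\cE$ over $R$, with $D\otimes_R\cE\simeq Y$, such that the datum is valid on $U\otimes_R\cE$ for every right $R$-module $U$, each $\Xi(\cE)$ is a finitely generated free $R$-module, and
$$\Xi(U\otimes_R\cE)=U\otimes_R\Xi(\cE)$$
naturally in $U$ and compatibly with the maps of the datum. If $Y$ is admissible, we may suppose that all $U\otimes_R\cE$ are admissible. These properties persist over larger models.
\end{Lemma}

\begin{proof}
Compact objects and their morphisms descend along filtered colimits of algebras (cf.\ \cite[Section 2]{TV}). So $Y\simeq D\otimes_R\cE$ for some $R$ and $\cE$. Let $X$ be one of the objects occurring in the datum, and put $C=\RHom(X,\cE)$. Then $\RHom(X,U\otimes_R\cE)=U\otimes^{\mathbf L}_RC$. The cohomology modules of $C$ are finitely presented, because $R$ is coherent and $\cT$ is Hom-finite.

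In case (a) let $g=\dim R$. After inverting an element of $R$, the modules $H^0(C),\dots,H^g(C)$ are free. The K\"unneth spectral sequence then gives
$$H^0(U\otimes^{\mathbf L}_RC)=U\otimes_RH^0(C).$$
In case (b), $C$ is a direct sum of shifts of two-term complexes of finitely generated projective modules, at most two of which meet degree $0$. Over $D$ each of these two is the sum of a contractible complex and a complex of free modules with zero differential. The same therefore holds over some larger model. Over that model $H^0(C)$ is free and the displayed formula holds.

The modules $f^*(\cE)$ are now the images of finitely many matrices. Over $D$ these images are free direct summands with free complements. This fact, the freeness of the $\Xi$ and the validity of the datum are expressed by finitely many matrix identities. They hold over some model, and they survive tensoring with $U$. For admissibility, add to the datum the finitely many functors $\Hom(S,-)$, $S\in\cS$, that are relevant to $\cE$.
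\end{proof}

In case (a) the same argument applies to $\Hom_{\cT_R}(\cE,\cE')$ for two families: after a localisation this module is free and commutes with base change.

\begin{Prop}\label{realise}
Let $G$ be an admissible indecomposable endofinite object of finite level. Suppose that its residue algebra $D$ is $k$, or the function field of a curve, or $\bF$.
\begin{enumerate}
\item $G$ underlies an object of $\cT_D$ for which $D\to\End(G)\to D$ is the identity.
\item If $D\neq k$, then $G\simeq D\otimes_R\cG$ for a faithful family $\cG$ over a model $R$. In the case of a curve, $R$ has fraction field $D$.
\item If $D=\bF$, we may suppose that there is a definable datum, valid on all $U\otimes_R\cG$, containing a subquotient $\Theta$ with two operators such that $\Theta(U\otimes_R\cG)\simeq U$ as $\Lambda$-modules, naturally in $U$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) The algebra $D$ has Hochschild dimension at most one. For a curve this follows from smoothness. For $\bF$ it follows because homomorphisms from $\bF$ lift along nilpotent extensions, by the universal property. The radical of $\End(G)$ is nilpotent, so $\End(G)\to D$ has a section. The obstructions to extending the section to an $A_\infty$-action of $D$ on $G$ lie in the groups $\HH^n(D,\Hom(G,G[2-n]))$ for $n\geq3$; see \cite[Appendix B]{LH} or \cite{RV}. These groups vanish, so $G$ underlies an object of $\cD_D$.

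We show that this object is compact. All composition factors of $\Hom(X',G)$ over $\End(G)$ are one dimensional over $D$. Hence $\Hom(X',G)$ is finite dimensional over $D$ for every $X'\in\cT$. The kernel $\Omega$ of $D\otimes D\to D$ is a projective bimodule, and there is a triangle
$$\Omega\otimes_DG\lra D\otimes G\lra G\lra\Omega\otimes_DG[1]$$
in $\cD_D$. Let $G$ be built from $X$, and put $P=D\otimes(X\oplus X[1])$. The triangle shows that $G$ is a summand of an object of $(\Add P)^{*\ell}$ in $\cD_D$, for some $\ell$.

Put $G_0=G$. Inductively choose a morphism $P^{n_i}\to G_i$ which is surjective on $\Hom_{\cD_D}(P,-)$, and let $G_{i+1}$ be its cone. We can take $n_i$ finite, since all the spaces $\Hom(X',G_i)$ remain finite dimensional over $D$. By Lemma~\ref{ghost} the composite $G\to G_\ell$ is zero. Its cone is compact, and so $G$ is compact.

(2) and (3). Choose a model $R_0$ over which $G$ comes from a family $\cG_0$. For a curve we require $R_0$ to have fraction field $D$. Choose $X$ such that all $U\otimes_{R_0}\cG_0$ are built from $X$. Let $\Theta=D$ be the simple $\End(G)$-module. Consider the following modules and maps:
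\begin{itemize}
\item a composition series of $\Hom(X,G)$, with an isomorphism from each factor to $\Theta$;
\item the right multiplications on $\Theta$ by $a$ and $b$ if $D=\bF$, and by algebra generators of $R_0$ otherwise.
\end{itemize}
They form a definable datum by Lemma~\ref{endofinite}. Lemma~\ref{spread} gives a larger model $R$ and $\cG=R\otimes_{R_0}\cG_0$. We may suppose that $\Theta(\cG)=R$, with the operators still given by right multiplication. Then $\Theta(U\otimes_R\cG)=U$ as a module over $\Lambda$, respectively $R_0$. This proves (3).

The maps $\Lambda\to R$, respectively $R_0\to R$, are ring epimorphisms. So every morphism $U\otimes_R\cG\to U'\otimes_R\cG$ induces an $R$-linear map $U\to U'$, and non-isomorphic modules give non-isomorphic objects. Let $U$ be indecomposable and let $\varepsilon$ be an idempotent of $U\otimes_R\cG$. Replacing $\varepsilon$ by $1-\varepsilon$ if necessary, we have $\Theta(\varepsilon)=0$. Then $\varepsilon$ vanishes on all factors of the filtration of $\Hom(X,U\otimes_R\cG)$ given by the datum. Being idempotent, it vanishes on the whole space. By Lemma~\ref{ghost}, $\varepsilon=0$.
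\end{proof}

\section{The dichotomy and its proof}\label{mainsection}

\subsection{Two criteria for wildness}

We say that $\cX$ is \emph{definably wild} if it is wild and the functor $F$ can be chosen as follows. There is a definable datum, valid on $F(U)$ for every $\Lambda$-module $U$, containing a subquotient $\Psi$ with two operators such that $\Psi(F(U))\simeq U$ naturally in $U$.

\begin{Prop}\label{freefield}
If some admissible indecomposable endofinite object of finite level has residue algebra $\bF$, then $\cX$ is definably wild.
\end{Prop}

\begin{proof}
Take $R$, $\cG$ and $\Theta$ from Proposition~\ref{realise}. The $R$-modules are the $\Lambda$-modules on which a certain full matrix is invertible. They are closed under extensions, and for some $d\geq2$ those of dimension $d$ form a non-empty open subset of $M_d(k)^2$. This subset contains two non-isomorphic simple $\Lambda$-modules $\Sigma_0$ and $\Sigma_1$. The space $\Ext^1_\Lambda(\Sigma_0,\Sigma_1)$ has dimension $d^2$, so we may choose linearly independent elements $\xi_0,\xi_1,\xi_2$ in it.

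For a $\Lambda$-module $U$ let $B(U)$ be the extension of $U\otimes\Sigma_0$ by $U\otimes\Sigma_1$ with class $1\otimes\xi_0+a\otimes\xi_1+b\otimes\xi_2$. The functor $B$ is exact and fully faithful. Put $F(U)=B(U)\otimes_R\cG$. This functor has the form required in Definition~\ref{wilddef}, with $X_0=\Sigma_0\otimes_R\cG[-1]$ and $X_1=\Sigma_1\otimes_R\cG$, and with $f_i$ induced by $\xi_i$. Hence $\cX$ is wild.

We have $\Theta(F(U))=B(U)$. The extensions of modules in $\Add\Sigma_0$ by modules in $\Add\Sigma_1$ are the modules over a finite dimensional quotient of $\Lambda$, and this quotient is Morita equivalent to the Kronecker algebra with $d^2$ arrows. So there are elements $\varepsilon_0,\varepsilon_1,\alpha_0,\alpha_1,\alpha_2\in\Lambda$ with the following property:
\begin{equation}\label{recover}
B(U)\varepsilon_0\simeq U\simeq B(U)\varepsilon_1,\quad\text{and }\alpha_0,\alpha_1,\alpha_2\text{ induce }1,a,b\text{ between these spaces.}
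\end{equation}
We take $\Psi=\Theta\varepsilon_0$, with the operators obtained from $\alpha_1$ and $\alpha_2$ by composing with the inverse of $\alpha_0$. These are obtained from the given datum by sums, intersections and projections.
\end{proof}

The second criterion is the central step. It rests on the wildness of nilpotent operators with an invariant subspace (cf.\ \cite{RS}), in a form which is insensitive to nilpotent perturbations of the operator.

\begin{Prop}\label{criterion}
Let $K$ be an algebraically closed extension of $k$, let $Y\in\cT_K$ be admissible, and let $r\in\End_{\cT_K}(Y)$. Let $\Xi$ be a definable $\End(Y)$-module, $\Xi'$ a submodule, and $y$ an endomorphism of the module $\Xi$ which preserves $\Xi'$. Suppose that
$$r\Xi\subseteq\Xi',\qquad r\Xi'=0,$$
and that $r$ is non-zero on the generalised eigenspace of $y$ for some eigenvalue $\mu\in K\setminus k$. Then $\cX$ is definably wild.
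\end{Prop}

\begin{proof}
\emph{Step 1: restriction to an arc.} By Lemmas~\ref{endofinite} and~\ref{spread}, all the data descend to a family $\cE$ over a model $R\subseteq K$ with an endomorphism $r$. Along with each $\Hom(X,-)$ in the datum we include $\Hom(X[-1],-)$. We may suppose that the eigenvalues of $y$ lie in $R$ and that their non-zero differences are invertible. Then $\Xi(\cE)$ and $\Xi'(\cE)$ split into generalised eigenspaces. After a further localisation, the image and the cokernel of $r:\Xi(\cE)\to\Xi'(\cE)$ are projective.

Since $\mu$ is not constant, there is a homomorphism $R\to O=k[[s]]$ sending $\mu$ to $c+t$, where $c\in k$ and $0\neq t\in sO$. Put $z=y-c$. Let $N'\subseteq N$ be the summands of $O\otimes_R\Xi'(\cE)\subseteq O\otimes_R\Xi(\cE)$ belonging to $\mu$, and put $I=rN$. On the other summands $z$ is invertible. We have
$$0\neq I\subseteq N'\subseteq N,\qquad rN'=0,$$
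and $I$, $N'/I$, $N/N'$ are free $O$-modules. Choose $e\geq1$ with $(z-t)^eN=0$. As operators on $N$,
\begin{equation}\label{compare}
z^{n+e}\in t^nO[z]\quad\text{and}\quad t^{n+e}\in z^nO[z]\qquad\text{for all }n\geq0.
\end{equation}
Moreover $z$ is injective on $I$, $N'/I$ and $N/N'$. Hence the maps
$$I/zI\lra N'/zN'\lra N/zN$$
are injective, and $I/zI$ is a non-zero finite dimensional vector space.

\medskip

\emph{Step 2: a functor on $\Lambda$-modules.} For a right $\Lambda$-module $U$ put $\bar U=U\oplus U$. Let $U_1=\dots=U_5=U$, and define $\pi_j:\bar U\to U_j$, for $j=1,\dots,5$, by sending $(u,u')$ to
$$u,\quad u',\quad u'-u,\quad u'-ua,\quad u'-ub$$
respectively. The functor $U\mapsto(\bar U;\ker\pi_1,\dots,\ker\pi_5)$ to vector spaces with five subspaces is fully faithful. Let also $U_6=\bar U$ and $\pi_6=\mathrm{id}$. With $\omega=4e$, put
$$V=\bigoplus_{j=1}^6U_j\otimes O/t^{2j\omega},\qquad V'=\bar U\otimes O/t^{6\omega},$$
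and define an $O$-linear map $\iota:V'\to V$ by $\iota(u\otimes1)=\sum_j\pi_j(u)\otimes t^{j\omega}$. Its sixth component shows that $\iota$ is injective. Define
$$Y(U)=\cone\Big(\binom{\iota\otimes1}{-1\otimes r}:V'\otimes_R\cE\lra(V\otimes_R\cE)\oplus(V'\otimes_R\cE)\Big).$$
We represent $r$ by an endomorphism of a cofibrant dg bimodule, so that this is a functor of $U$ with values in dg modules. The object $Y(U)$ is an extension of $(V/\iota V')\otimes_R\cE$ by $V'\otimes_R\cE$, and therefore it is admissible.

For an $R[r]$-module $H$, let $E(H)$ be the cokernel of the map
$$V'\otimes_RH\lra(V\otimes_RH)\oplus(V'\otimes_RH)$$
given by the same formula. This map is injective when $H$ is projective over $R$. Hence $E$ is right exact, and it preserves short exact sequences of $R$-projective modules. The long exact sequence of the cone gives $\Hom(X,Y(U))=E(\Hom(X,\cE))$ for the objects $X$ in the original datum. It follows that this datum is valid on $Y(U)$, with
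$$\Xi(Y(U))=E(\Xi(\cE)),\qquad\Xi'(Y(U))=E(\Xi'(\cE)).$$

\medskip

\emph{Step 3: recovering the five subspaces.} Write $Q=\Xi(Y(U))$ and $Q'=\Xi'(Y(U))$. Let
$$W=(Q'\cap zQ)/zQ'.$$
For $1\leq j\leq5$ let $W_j\subseteq W$ consist of the classes of those $v\in Q'\cap zQ$ for which
\begin{equation}\label{height}
z^{(j-1)\omega+e}v\in z^{2j\omega}Q.
\end{equation}
Every endomorphism of $Y(U)$ in $\cD$ acts on $W$ and preserves the $W_j$. We claim that, naturally in $U$,
\begin{equation}\label{five}
W=\bar U\otimes I/zI,\qquad W_j=\ker\pi_j\otimes I/zI.
\end{equation}

The summands on which $z$ is invertible do not contribute. So we may suppose that $Q$ and $Q'$ are formed from $N$ and $N'$, with tensor products over $O$. By (\ref{compare}) we have $t^\omega N\subseteq zN$ and $t^\omega N'\subseteq zN'$. Therefore
\begin{align*}
Q'/zQ'&=\Big(\bigoplus_jU_j\otimes N'/zN'\Big)\oplus\big(\bar U\otimes N'/zN'\big),\\
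Q/zQ&=\Big(\bigoplus_jU_j\otimes N/zN\Big)\oplus\big(\bar U\otimes N/(I+zN)\big).
\end{align*}
The kernel of $Q'/zQ'\to Q/zQ$ is thus $\bar U\otimes I/zI$. This is the first formula.

Let $u\in\ker\pi_j$ and $w\in N$. In $Q$ the element $v=(0,u\otimes rw)$ is equal to
$$\Big(\sum_{i\neq j}\pi_i(u)\otimes t^{i\omega}w,\;0\Big).$$
By (\ref{compare}), the element $z^{(j-1)\omega+e}t^{i\omega}w$ lies in $t^{2i\omega}N$ when $i<j$, and in $z^{2j\omega}N$ when $i>j$. So $v$ satisfies (\ref{height}), and $\ker\pi_j\otimes I/zI\subseteq W_j$.

Conversely, let $v\in Q'\cap zQ$ satisfy (\ref{height}). Represent it by a pair $(v_0,v_1)$ with $v_0\in V\otimes_ON'$ and $v_1\in\bar U\otimes N'$. The map $(1\otimes r,\iota\otimes1)$ induces a map $Q\to V\otimes_ON$ which commutes with $z$ and kills $v_0$. Taking its $j$-th component, and writing $w=(\pi_j\otimes1)(v_1)$, we obtain
$$z^{(j-1)\omega+e}t^{j\omega}w\in U_j\otimes(z^{2j\omega}N+t^{2j\omega}N).$$
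By (\ref{compare}) this gives $z^{(2j-1)\omega+2e}w\in U_j\otimes z^{2j\omega-e}N$. Since $\omega>3e$ and $z$ is injective on $N$, we conclude that $w\in U_j\otimes zN$. As $I/zI$ embeds in $N/zN$, the class of $v$ lies in $\ker\pi_j\otimes I/zI$. This proves (\ref{five}).

\medskip

\emph{Step 4: the free field.} Take $U=\bF$. Then $Y(\bF)$ belongs to $\cT_\bF$, so it is endofinite of finite level. Let $\Gamma=\End(Y(\bF))$. Since $\End_\Lambda(\bF)=\bF$, formula (\ref{five}) gives a homomorphism
$$\Gamma\lra\bF\otimes\End_k(I/zI)$$
whose image contains $\bF\otimes1$. The division algebra $\bF$ has centre $k$, so the image is $\bF\otimes C$ for a subalgebra $C$ of $\End_k(I/zI)$. The definable $\Gamma$-module $W$ therefore has a composition factor $\bF\otimes\Sigma$ with $\Sigma$ a simple $C$-module. The endomorphism ring of this factor is $\bF^{op}$. By Lemma~\ref{endofinite}(3), some indecomposable summand of $Y(\bF)$ has residue algebra $\bF$. Proposition~\ref{freefield} completes the proof.
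\end{proof}

\subsection{Generic objects in the absence of wildness}

In this subsection we suppose that $\cX$ is not definably wild. We fix an algebraically closed extension $K$ of $k$ and an admissible object $Y\in\cT_K$. We use the notation $\Gamma$, $J$, $G_i$, $D_i$, $\Theta_i$ of Lemma~\ref{endofinite}. As $K\subseteq\Gamma$, every definable $\Gamma$-module is a finite dimensional $K$-vector space.

\begin{Lemma}\label{degreeone}
Each $D_i$ is $k$ or the function field of a curve over $k$.
\end{Lemma}

\begin{proof}
Write $Y=K\otimes_{K_0}Y_0$, with $K_0$ a finitely generated field over $k$ and $Y_0\in\cT_{K_0}$. In $\cD$ the object $Y$ is a coproduct of copies of $Y_0$. By Lemma~\ref{endofinite}, $D_i^{op}$ acts $K_0$-linearly on the non-zero finite dimensional space $\Theta_i(Y_0)$. So $D_i$ satisfies a polynomial identity, and by Kaplansky's theorem it is finite over its centre. The centre embeds in a finite extension of $K_0$, so it is finitely generated over $k$. By Tsen's theorem it now suffices to show that the centre has transcendence degree at most one.

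Suppose that it contains algebraically independent elements $x$ and $y$. They act on $\Theta=\Theta_i$ as commuting $K$-linear operators. Let $(\lambda,\mu)$ be a pair of simultaneous eigenvalues. Then $\lambda$ and $\mu$ are algebraically independent, since the field $k(x,y)$ acts on $\Theta$. By Lemma~\ref{spread} we descend $Y$, $\Theta$, $x$ and $y$ to a family $\cE$ over a model $R$. We may suppose that the eigenvalues of $x$ and of $y$ lie in $R$, that their non-zero differences are invertible, and that $R$ is flat over $k[\lambda,\mu]$. Let $N\subseteq\Theta(\cE)$ be the generalised $\lambda$-eigenspace of $x$, and choose $e\geq1$ with $(x-\lambda)^eN=0$.

Choose $c\in k$ such that $t=\lambda-c$ is not invertible in $R$, and a prime $\fp$ minimal over $t$. By flatness, $\fp\cap k[\lambda,\mu]=(t)$. So the image $\bar\mu$ of $\mu$ in the residue field of $\fp$ is not in $k$. Let $K'$ be an algebraic closure of that field. Cohen's structure theorem gives an injective local homomorphism $R_\fp\to O=K'[[s]]$ of $k$-algebras. Put
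$$Y'=(O/t^{2e+1})\otimes_R\cE\in\cT_{K'},$$
and let $r$ be multiplication by $t^{2e}$. The object $Y'$ is admissible.

The generalised $c$-eigenspace of $x$ on $\Theta(Y')$ is $\Xi=(O/t^{2e+1})\otimes_RN$. Both $\Xi$ and $\Xi'=(x-c)^e\Xi$ are stable under $\End(Y')$ and under $y$. Since $x-c=(x-\lambda)+t$, we have $\Xi'\subseteq t\Xi$ and $t^{2e}\Xi\subseteq\Xi'$. Hence $r\Xi\subseteq\Xi'$ and $r\Xi'=0$. The summand of $\Xi$ belonging to the eigenvalue $\bar\mu$ of $y$ is a non-zero free $O/t^{2e+1}$-module, so $r$ does not vanish on it. By Proposition~\ref{criterion}, $\cX$ is definably wild, contrary to our assumption.
\end{proof}

Now let $G$ be one of the $G_i$, and suppose that its residue algebra $L$ is the function field of a curve. We regard $G$ as an object of $\cT_L$ by Proposition~\ref{realise}. Choose $y\in L\setminus k$, so that $G$ also belongs to $\cT_{k(y)}$. The rings
$$B_0=k(y)\otimes K\subseteq B_1=L\otimes K$$
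are hereditary domains, and they act on $M=\Hom(G,Y)$.

We shall use the following observation twice. The complex $\RHom(G,Y)$ of $B_1$-modules is isomorphic in the derived category to its cohomology. So a $B_1$-linear map $H\to M$ lifts to a map $H\to\RHom(G,Y)$. By adjunction it yields a morphism
\begin{equation}\label{evaluation}
H\otimes_LG\lra Y\quad\text{in }\cD_K.
\end{equation}
In $\cD$ the source is a coproduct of copies of $G$, indexed by an $L$-basis of $H$, and the components of the morphism are the images in $M$ of the basis elements. The source belongs to $\cT_K$ if $H$ is finite dimensional over $K$. The same statements hold with $B_0$ and $k(y)$ in place of $B_1$ and $L$.

\begin{Lemma}\label{divisible}
The $B_1$-module $JM$ is divisible.
\end{Lemma}

\begin{proof}
We first construct a $\Gamma$-submodule $M_0\subseteq M$ which is a divisible $B_0$-module and for which $M/M_0$ is definable.

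For a $k$-vector space $V$ let $\bA(V)$ be the restricted product of the spaces $V((t_p))$ with respect to the subspaces $V[[t_p]]$. Here $p$ runs through $k\cup\{\infty\}$, with $t_p=y-p$ and $t_\infty=y^{-1}$. There is a natural exact sequence of $k(y)$-modules
$$0\lra k(y)\otimes V\lra\bA(V)\lra\Hom_k(k(y),V)\lra0,$$
where the second map sends $\alpha$ to $\varphi\mapsto\sum_p\operatorname{res}_p(\alpha_p\varphi\,dy)$. Indeed, the composite is zero by the residue theorem. By partial fractions, the subspace
$$t_\infty V[[t_\infty]]\times\prod_{p\in k}V[[t_p]]$$
is a complement of $k(y)\otimes V$ and maps bijectively onto the third term.

Apply these exact functors to dg $\cA$-modules, evaluate at $Y$, and take morphisms from $G$ in $\cD_{k(y)}$. With $P^j=\Hom_{\cD_{k(y)}}(G,k(y)\otimes Y[j])$ we obtain an exact sequence
$$\Hom_{\cD_{k(y)}}(G,\bA(Y))\lra M\lra P^1\lra\Hom_{\cD_{k(y)}}(G,\bA(Y)[1]),$$
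which is linear over $\Gamma$ and over $k(y)$. Let $M_0$ be the image of the first map.

The cohomology spaces of $Y$ are finite dimensional over $K$, so $\bA(K)\otimes_KY\to\bA(Y)$ is a quasi-isomorphism. For $\lambda\in K\setminus k$ the element $y-\lambda$ is invertible in $\bA(K)$. Hence $\bA(K)$ is a vector space over the fraction field $K(y)$ of $B_0$. By d\'evissage from the case $G=k(y)\otimes X$, each $P^j$ is a finitely generated $B_0$-module and
$$\Hom_{\cD_{k(y)}}(G,\bA(Y)[j])=\bA(K)\otimes_{B_0}P^j.$$
Thus $M_0$ is divisible, and $M/M_0$ is the torsion submodule of $P^1$. In particular $M/M_0$ is finite dimensional over $K$.

As a dg $\cA$-module, $Y$ is quasi-isomorphic to a filtered union of compact semifree modules. Since $G$ is compact in $\cD_{k(y)}$, a finite $K$-basis of $M/M_0\subseteq P^1$ consists of morphisms which factor through objects $k(y)\otimes X[1]$, by means of morphisms $X\to Y$ with $X\in\cT$. Each $G\to k(y)\otimes X[1]$ defines a $\Gamma$-linear map $\Hom(X,Y)\to P^1$. The sum of the images of these maps contains $M/M_0$. So $M/M_0$ is definable.

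The finite dimensional $B_0$-module $M/JM$ has no non-zero divisible submodule, whence $M_0\subseteq JM$. Suppose that the inclusion is strict. As $J$ is nilpotent, $M_0+J^2M\neq JM$. Put
$$\Xi=M/(M_0+J^2M),\qquad\Xi'=J\Xi\neq0.$$
These are definable modules on which $y$ acts $\Gamma$-linearly. We regard them as functors on $\Add Y$. Every non-zero polynomial in $y$ over $k$ acts invertibly on them.

Since $M_0$ is injective over $B_0$, we can write $JM=M_0\oplus H$ with $H$ finite dimensional over $K$. Let $r:Z=H\otimes_{k(y)}G\to Y$ be the morphism (\ref{evaluation}). Its components $G\to Y$ belong to $JM$, so $r\Xi(Z)\subseteq\Xi'(Y)$ and $r\Xi'(Z)=0$. Some component $\rho$ has non-zero image in $\Xi$. If $\varepsilon\in\Gamma$ is the idempotent of $G$, then $\Xi(\rho)$ sends the class of $\varepsilon$ in $\Xi(G)=\varepsilon\Xi$ to the class of $\rho$. Hence $\Xi(r)\neq0$. Regard $r$ as an endomorphism of the admissible object $Z\oplus Y$ of $\cT_K$. No eigenvalue of $y$ lies in $k$, so Proposition~\ref{criterion} gives a contradiction.

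We have shown that $JM=M_0$ is divisible over $B_0$. It is then divisible over $B_1$, because every non-zero element of $B_1$ divides a non-zero element of $B_0$.
\end{proof}

\begin{Prop}\label{structure}
Suppose that $\cX$ is not definably wild, and let $Y$ be an admissible indecomposable object of $\cT_K$. Then one of the following holds.
\begin{enumerate}
\item $Y\simeq K\otimes G$ for an indecomposable object $G$ of $\cX$.
\item $Y\simeq\big((R\otimes K)/\fn^j\big)\otimes_R\cG$, where $\cG$ is a faithful family over the coordinate ring $R$ of a smooth affine curve, $\fn$ is a maximal ideal of $R\otimes K$, and $j\geq1$.
\end{enumerate}
\end{Prop}

\begin{proof}
By Lemma~\ref{degreeone} and Proposition~\ref{realise}, each $G_i$ belongs to $\cT_{D_i}$. The surjection $\Hom(G_i,Y)\to\Theta_i$ has a $D_i\otimes K$-linear section. This is clear if $D_i=k$. Otherwise its kernel is an injective module by Lemma~\ref{divisible}. As in (\ref{evaluation}), the sections give a morphism
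$$\bigoplus_i\Theta_i\otimes_{D_i}G_i\lra Y$$
in $\cT_K$. By construction and Lemma~\ref{endofinite}(3) it is bijective on each functor $\Theta_i$. By Lemma~\ref{endofinite}(4) it is an isomorphism.

Since $Y$ is indecomposable in $\cT_K$, there is only one index $i$, and $\Theta_i$ is an indecomposable $D_i\otimes K$-module of finite length. If $D_i=k$ we obtain (1). Otherwise $\Theta_i$ is the quotient of the Dedekind domain $D_i\otimes K$ by a power of a maximal ideal, and Proposition~\ref{realise}(2) gives (2).
\end{proof}

\subsection{The main result}

\begin{Theorem}\label{main}
Let $k$ be an algebraically closed field, and let $\cT$ be an essentially small Hom-finite algebraic triangulated $k$-category with split idempotents. Then $\cT$ is either tame or wild, and not both. More generally, the following conditions are equivalent for the category $\cX$ of Section~\ref{defsection}.
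\begin{enumerate}
\item $\cX$ is not tame.
\item There is a family over an affine surface whose fibres are pairwise non-isomorphic indecomposable objects of $\cX$.
\item $\cX$ is wild.
\item $\cX$ is definably wild.
\end{enumerate}
\end{Theorem}

\begin{proof}
Clearly (4) implies (3). Restricting a faithful family over $\Lambda$ to $k[a,b]$ shows that (3) implies (2).

For the other two implications we need a preliminary observation. Given two families $\cE$ and $\cE'$ over an affine variety, the remark after Lemma~\ref{spread} and Noetherian induction give a finite stratification by affine varieties. Over each stratum the spaces of morphisms between the fibres form a trivial vector bundle. Its total space carries a tautological morphism, whose cone is again a family.

This has two consequences. First, by induction on $\ell$, the objects of $\{X\}^{*\ell}$ all occur as fibres of finitely many families. Second, the set of points where the fibres of $\cE$ and $\cE'$ are isomorphic is constructible. Indeed, by Lemma~\ref{ghost} the vanishing of the tautological cone is detected by a single functor $\Hom(X,-)$. So it is a constructible condition, and Chevalley's theorem applies.

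Suppose that (2) holds, with a family $\cE$ over a surface $\Sigma$, and that $\cX$ is tame. Apply Definition~\ref{tamedef} to the fibres of $\cE$. For fixed $i$ and $j$, the objects $(R_i/\fm^j)\otimes_{R_i}\cG_i$ are the fibres of a family over the curve $C_i=\operatorname{Spec}R_i$, obtained from an infinitesimal neighbourhood of the diagonal. The pairs in $\Sigma\times C_i$ with isomorphic fibres form a constructible set. This set has at most one point over each point of $C_i$, so its dimension is at most one. Finitely many such sets cannot cover all but finitely many points of $\Sigma$. Hence (2) implies (1).

Finally suppose that (4) fails. We show that $\cX$ is tame. By the first consequence above, it suffices to treat the admissible indecomposable summands of the fibres of one family $\cE$. By Noetherian induction we may suppose that the base is irreducible, and we need only treat a dense open subset of it. Let $K$ be an algebraic closure of its function field. Decompose the base change of $\cE$ to $K$ into indecomposable objects $Y_1,\dots,Y_m$ of $\cT_K$.

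This decomposition descends to a decomposition $\bigoplus\cE_q$ over a model $R'\subseteq K$ containing the coordinate ring of the base. We may suppose that $\End_{\cT_{R'}}(\cE_q)$ commutes with base change and is the direct sum of $R'$ and a nilpotent ideal. Then all fibres of $\cE_q$ are indecomposable. If $Y_q$ is not admissible, Lemma~\ref{spread} lets us suppose that no fibre of $\cE_q$ is admissible.

If $Y_q$ is admissible, apply Proposition~\ref{structure} and enlarge $R'$ so that the resulting isomorphism descends. In the first case all fibres of $\cE_q$ are isomorphic. In the second case $\fn$ comes from the ideal $\fn'$ of the graph of a homomorphism $R\to R'$, and
$$\cE_q\simeq\big((R\otimes R')/\fn'^{\,j}\big)\otimes_R\cG.$$
Its fibres have the form $(R/\fm^j)\otimes_R\cG$. The image of $\operatorname{Spec}R'$ contains a dense open subset of the base. So $\cX$ is tame, and (1) implies (4).
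\end{proof}

\section{Some consequences for singularities, degenerations and modules}\label{lastsection}

Our families were defined by means of a dg category, and a triangulated category over a field may have inequivalent enhancements; see \cite{RSV}. Wildness, however, is a condition on cones alone.

\begin{Cor}
Tameness of $\cT$ does not depend on the enhancement. It is invariant under arbitrary $k$-linear triangle equivalences.
\end{Cor}

The stable category of a Gorenstein isolated singularity is Hom-finite \cite{Auslander}, and its idempotents split when the ring is complete. So Theorem~\ref{main} applies to the categories in which Yoshino \cite{Yoshino} studied degenerations.

\begin{Cor}
Let $A$ be a complete local Gorenstein $k$-algebra of any dimension, with residue field $k$ and an isolated singularity. The stable category of maximal Cohen--Macaulay $A$-modules is either tame or wild, and not both.
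\end{Cor}

The same conclusion holds for the perfect derived category of any dg algebra whose cohomology is finite dimensional in each degree. It also holds for the stable category of Gorenstein projective modules over any finite dimensional algebra.

\begin{Rem}
The curves in Definition~\ref{tamedef} cannot always be chosen rational. The bounded derived category of an elliptic curve is tame by Atiyah's classification \cite{Atiyah}. Its skyscraper sheaves form a bounded set and have pairwise different determinants, whereas the determinant is constant on a family over a rational curve.
\end{Rem}

We return to degenerations. Write $U\leq_{deg}U'$ if the $\Lambda$-module $U'$ lies in the closure of the orbit of $U$.

\begin{Theorem}\label{degeneration}
If $\cT$ is not tame, the functor $F$ can be chosen so that
$$U\leq_{deg}U'\iff F(U)\leq_\Delta F(U')$$
for all $\Lambda$-modules $U$ and $U'$ of the same finite dimension.
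\end{Theorem}

\begin{proof}
The proof of Theorem~\ref{main} obtains wildness from Proposition~\ref{freefield}. We use the functors $F$, $B$ and $\Theta$ constructed there.

If $U\leq_{deg}U'$, then both are modules over the finite dimensional algebra $\Lambda/\operatorname{ann}U$. By \cite{Zwara} there is an exact sequence $0\to Z\to Z\oplus U\to U'\to0$ of finite dimensional modules. By Fitting's lemma the endomorphism of $Z$ may be taken nilpotent. Applying $F$ gives $F(U)\leq_\Delta F(U')$.

Conversely, let $F(U')$ be the cone of $\binom vu:Z\to Z\oplus F(U)$ with $v$ nilpotent. Following \cite{Riedtmann,SZ}, form the family
$$\cE=\cone\Big(\binom{v+t}{u}:k[t]\otimes Z\lra k[t]\otimes(Z\oplus F(U))\Big)$$
over $k[t]$. Its fibre $\cE_c$ is $F(U')$ for $c=0$ and $F(U)$ for $c\neq0$.

Let $X$ and $f$ occur in the datum for $\Theta$. By Lemma~\ref{spread}, the dimensions of $\Hom(X,F(U))$ and $f^*(F(U))$ depend only on $\dim U$. So the dimensions of $\Hom(X,\cE_c)$ and $f^*(\cE_c)$ do not depend on $c$. The universal coefficient sequence then shows that $\Hom(X,\cE)$ and $\Hom(X,\cE[1])$ are torsion free over $k[t]$. Consequently $\Hom(X,\cE)$ is free with fibres $\Hom(X,\cE_c)$, and $f^*(\cE)$ is a direct summand with fibres $f^*(\cE_c)$.

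The datum is valid on every fibre, and hence on $\cE$. Thus $\Theta(\cE)$ is a family of $\Lambda$-modules, free over $k[t]$, with fibre $B(U')$ at $0$ and $B(U)$ elsewhere. Applying (\ref{recover}) to it, we obtain such a family with fibre $U'$ at $0$ and $U$ elsewhere. Hence $U\leq_{deg}U'$.
\end{proof}

We end with module categories. Interpretation functors, that is, functors given by pairs of positive primitive formulas, are discussed in \cite{GP}.

\begin{Cor}
Let $A$ be a finite dimensional $k$-algebra which is wild in the sense of Drozd. There are a representation embedding $F:\Mod\Lambda\to\Mod A$ and an interpretation functor $\Psi$ with $\Psi F\simeq\mathrm{id}$. The domain of $\Psi$ is a finitely axiomatisable definable subcategory of $\Mod A$ containing the image of $F$. In particular, the theory of $A$-modules interprets the theory of $\Lambda$-modules, and for countable $k$ it is undecidable.
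\end{Cor}

\begin{proof}
Take $\cT=D^b(\fmod A)$ and $\cX=\fmod A$. For $X\in\cT$, the functor $\Hom_{D(A)}(X,-)$ commutes with coproducts of copies of a bounded complex. So morphisms between objects of finite level may be computed in $D(A)$, and morphisms between families in the derived category of bimodules.

Wildness of $A$ gives a $k[a,b]$-$A$-bimodule, finitely generated and free over $k[a,b]$, with pairwise non-isomorphic indecomposable fibres. Its filtration by the powers of the radical of $A$ shows that it belongs to $\cT_{k[a,b]}$. Thus condition (2) of Theorem~\ref{main} holds, and $\fmod A$ is definably wild. In the construction of Proposition~\ref{freefield}, $X_0[1]$ and $X_1$ are modules. So $F$ is given by tensoring with a bimodule which is finitely generated and free over $\Lambda$.

Represent the objects and morphisms of the definable datum by complexes of finitely generated projective modules and chain maps. On $\Mod A$, each $\Hom(X,-)$ and each subfunctor $f^*$ is then given by a pair of positive primitive formulas. Validity of the datum is expressed by finitely many implications between such formulas. Hence $\Psi$ is an interpretation functor with a domain of the stated kind, and it is essentially surjective because $\Psi F\simeq\mathrm{id}$. Finally, the theory of $\Lambda$-modules is undecidable \cite[Chapter 17]{Prest}.
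\end{proof}

\end{document}
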